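# The Brown–Shields conjecture holds when log|f| ∈ Lᵖ for some p > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Brown–Shields conjecture on cyclic vectors in the Dirichlet space was recently disproved. We show that it becomes true if the automatic condition $\log|f|\in L^1$ is strengthened to $\log|f|\in L^p$ for some $p>1$. It stays false under every Orlicz condition of order $t^{1+o(1)}$. We also classify the invariant subspaces that contain a function with $\log|f|\in L^p$. Finally, we show that every counterexample decays at nearly the maximal rate along a set of radii of packing dimension one.

## 1. Introduction

The Dirichlet space $\mathcal D$ consists of the functions $f=\sum a_nz^n$ on the unit disc $\mathbb D$ with
$$\|f\|^2=\|f\|_{H^2}^2+D(f)=\sum (n+1)|a_n|^2<\infty,\qquad D(f)=\frac1\pi\int_{\mathbb D}|f'|^2dA .$$
An *invariant subspace* is a closed subspace invariant under multiplication by $z$. The smallest one containing $f$ is $[f]$, and $f$ is *cyclic* if $[f]=\mathcal D$.

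Let $m$ be normalized length on $\mathbb T$. A set is *polar* if it has outer logarithmic capacity zero, and "q.e." means outside a polar set. Boundary values are radial limits. Put
$$Z(f)=\{x\in\mathbb T: \lim_{r\to1}f(rx)=0\},\qquad \underline Z(f)=\{x\in\mathbb T:\liminf_{z\to x}|f(z)|=0\},$$
$$\mathcal D_E=\{g\in\mathcal D: g=0\text{ q.e. on }E\}.$$

Always $[f]\subset\mathcal D_{Z(f)}$. Brown and Shields [BS, Questions 11 and 12] asked two questions about outer $f\in\mathcal D$. Is $[f]$ of the form $\mathcal D_E$? Is $f$ cyclic whenever $Z(f)$ is polar? The second became the Brown–Shields conjecture.

### Previous results

An outer $f\in\mathcal D$ is cyclic if $\underline Z(f)$ is countable (Hedenmalm–Shields [HS], Richter–Sundberg [RS3]). El-Fallah, Kellay and Ransford [EKR] proved that it is cyclic if the $t$-neighbourhoods $E_t$ of $E=\underline Z(f)$ satisfy
$$m(E_t)=O(t^c)\ \text{ for some }c>0,\qquad \int_0\frac{dt}{m(E_t)}=\infty. \tag{1}$$
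The divergence in (1) is stronger than polarity, but is equivalent to it for generalized Cantor sets. Sufficient conditions in terms of iterated logarithms of $f$ are given in [AR].

Chen, Fang and Guo [CFG] answered both questions negatively. Malman [M] then constructed a polar Carleson set on which no Hölder continuous cyclic function vanishes. Smoothness therefore does not rescue the conjecture, and the problem is to find what does.

### New results

Call $f\in H^2\setminus\{0\}$ **tame** if there are $C,\varepsilon>0$ such that
$$\int_I\log^+\frac1{|f|}\,dm\le C\,m(I)^{\varepsilon}\quad\text{for every arc }I.$$
By Hölder's inequality, $f$ is tame if $\log|f|\in L^p(\mathbb T)$ for some $p>1$.

**Theorem A.** *If $f\in\mathcal D$ is outer and tame, then $[f]=\mathcal D_{Z(f)}$. In particular, $f$ is cyclic if and only if $Z(f)$ is polar.*

No continuity of $f$ and no regularity of its zero set is assumed.

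**Corollary.**

*(a) Every invariant subspace containing a tame function equals $\Theta H^2\cap\mathcal D_E$ for some inner function $\Theta$ and some $E\subset\mathbb T$.*

*(b) Let $E$ be closed with $\log\operatorname{dist}(\cdot,E)\in L^p(\mathbb T)$ for some $p>1$. This holds if $E$ has upper box dimension less than $1$. Then $[f]=\mathcal D_{Z(f)}$ for every outer $f\in\mathcal D$ with $\underline Z(f)\subset E$.*

Part (b) weakens the first condition in (1) and replaces the second by the necessary condition.

For cyclicity, a non-uniform radial bound with a large exceptional set is enough. Put
$$T(f)=\Big\{x\in\mathbb T:\ \limsup_{r\to1}\,(1-r)^\gamma\log\frac1{|f(rx)|}=+\infty\ \text{ for every }\gamma<1\Big\}\subset\underline Z(f).$$

**Theorem B.** *Let $f\in\mathcal D$ be outer. Suppose that $T(f)$ is covered by countably many closed sets of upper box dimension less than $1$, as happens when its packing dimension is less than $1$. Then $f$ is cyclic if and only if $Z(f)$ is polar.*

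This contains both the countable case and the theorem of [EKR]. The next result shows that the hypothesis "$L^p$ for some $p>1$" is sharp.

**Theorem C.** *Let $\Phi:[0,\infty)\to[0,\infty)$ be continuous and increasing, with $\Phi(t)=O(t^p)$ as $t\to\infty$ for every $p>1$. There is a noncyclic outer function $f\in\mathcal D\cap C(\overline{\mathbb D})$ such that $|f|\le1$, $Z(f)$ is polar, and $\int\Phi(\log(1/|f|))\,dm<\infty$.*

For this function $T(f)\subset Z(f)$ has Hausdorff dimension zero. So packing dimension cannot be replaced by Hausdorff dimension in Theorem B. We do not characterize the cyclic functions that fall outside Theorem B.

### Method

Our view of the problem is suggested by the one-sided Frostman theorem of Kozma and Olevskiĭ [KO]. There, control of half the spectrum of a distribution gives the conclusion of two-sided potential theory, because the other half obeys a growth bound. Sharpness is shown by exponentiating Herglotz transforms of measures on Cantor sets.

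The Brown–Shields problem is also one-sided. Its two-sided version, in which multiplication by $\bar z$ is allowed, is governed by capacity alone. Our arguments have parallels in [KO], though we do not use its theorems:

- Tameness plays the role of the growth bound.
- A Phragmén–Lindelöf argument removes an exceptional set (Theorem B).
- Exponentiated Herglotz kernels along a Cantor construction give sharpness (Theorem C).

The main new device is the cut-off (5) below.

## 2. Tools

### Known facts

Put $\Psi(a,b)=(a-b)\log(a/b)$. For $a\ge b$ it increases in $a$ and decreases in $b$. For a positive function $W$ on $\mathbb T$ let
$$\mathcal E(W)=\iint\frac{\Psi(W(x),W(y))}{|x-y|^2}\,dm(x)\,dm(y).$$
For a positive measure $\lambda$ on $\mathbb T$ let $U^\lambda(x)=\int\log\frac2{|x-t|}\,d\lambda(t)\ge0$. Then
$$\int U^\lambda dm=\|\lambda\|\log2,\qquad \int x^nU^\lambda dm=\frac1{2n}\int t^nd\lambda\quad(n\ge1).$$

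**(F1)** If $g$ is outer, then $2D(g)=\mathcal E(|g|^2)$, whether finite or not. This is Carleson's formula [C].

**(F2)** If $g,h\in\mathcal D$, $h$ is outer and $|g|\le C|h|$ a.e., then $g\in[h]$ [RS1, Corollary 5.5].

**(F3)** If $g,h$ are outer and $g,h,gh\in\mathcal D$, then $[gh]=[g]\cap[h]$ [RS2, Theorem 4.5].

**(F4)** Let $\mathcal M\ne\{0\}$ be an invariant subspace. Then $\mathcal M\ominus z\mathcal M$ is one-dimensional, and its nonzero elements are called *extremal functions*. If $\varphi$ is one, then $\mathcal M=[\varphi]$ and $g/\varphi\in H^2$ for all $g\in\mathcal M$. In particular, $\varphi$ is outer if $\mathcal M$ contains an outer function. Moreover, $\mathcal M=\Theta H^2\cap[h]$ with $\Theta$ inner and $h\in\mathcal D$ outer [R, RSh, RS2].

**(F5)** If $f\in\mathcal D$ is outer, $g\in\mathcal D$ and $|g|\le\operatorname{dist}(\cdot,\underline Z(f))$ a.e., then $g\in[f]$ [EKR, Theorem 3.1].

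**(F6)** Each $\mathcal D_E$ is an invariant subspace. The boundary function of $g\in\mathcal D$ exists and is continuous on the complement of an open set of arbitrarily small capacity. For each open $O\subset\mathbb T$ there is a positive measure $\mu$ with $\|\mu\|=\operatorname{cap}(O)$, $U^\mu\le1$ everywhere, and $U^\mu=1$ a.e. on $O$. This is standard potential theory; see [EKMR, Chapters 2, 3 and 9].

### Extremal functions

Identities of the following kind are known (compare [RY]). We include the proof.

**Lemma 1.** *Let $\varphi$ be an extremal function and $\chi=z\varphi$.*

*(i) After multiplying $\varphi$ by a constant, $|\varphi|^2=1-U^\nu$ a.e., where $\nu\ge0$ and $U^\nu\le1$ everywhere. In particular $|\varphi|\le1$.*

*(ii) On any open arc across which $\chi$ continues analytically, $\partial_r|\chi|^2>0$.*

*Proof.* Write $\chi=\sum b_jz^j$. The relations $\langle z^n\varphi,\varphi\rangle=0$ say that
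$$\sum_j(j+n)b_j\overline{b_{j+n}}=0\qquad(n\ge1).$$
Let $\nu_0$ be the balayage of $\pi^{-1}|\chi'|^2dA$ onto $\mathbb T$. For $n\ge1$,
$$\int x^nd\nu_0=\frac1\pi\int_{\mathbb D}z^n|\chi'|^2dA=\sum_j jb_j\overline{b_{j+n}}=-n\sum_jb_j\overline{b_{j+n}}=-n\int x^n|\varphi|^2dm .$$
So $|\varphi|^2+2U^{\nu_0}$ is a.e. a positive constant. Rescaling gives (i). The bound on $U^\nu$ holds everywhere by lower semicontinuity.

Next, for $n\ge0$,
$$\int x^n\,r\partial_r|\chi(rx)|^2dm=\sum_j(2j+n)b_j\overline{b_{j+n}}\,r^{2j+n}.$$
This is bounded by $(n+2)D(\chi)$. As $r\to1$ it tends to $\int x^nd\nu_0$ if $n\ge1$, and to $2\|\nu_0\|$ if $n=0$. Hence $r\partial_r|\chi(r\,\cdot)|^2\to\nu_0+\|\nu_0\|m$ as distributions, which gives (ii). ∎

### Local parts of a potential

Write $B(x,r)=\{y\in\mathbb T:|x-y|\le r\}$. For $0<\varepsilon\le1$, call a positive measure $\sigma$ *$\varepsilon$-regular* if $\sigma(B(x,r))\le C_\sigma r^\varepsilon$ for all $x,r$. Summing over dyadic annuli gives
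$$\int_{B(t,r)}|y-t|^{-\varepsilon/2}d\sigma(y)\le Cr^{\varepsilon/2}. \tag{2}$$
The measure $m$ is $1$-regular.

Let $\lambda\neq0$ be a positive measure with $U^\lambda\le2$ everywhere, so that $\|\lambda\|\le3$. For $s\ge0$ define
$$p_s(x,t)=\frac{e^{-s}}{e^{-s}+|x-t|},\qquad a_s(x)=\int p_s(x,t)\,d\lambda(t),\qquad R_s(x)=\int\log\Big(1+\frac{e^{-s}}{|x-t|}\Big)d\lambda(t).$$

**Lemma 2.** *Let $\sigma$ be $\varepsilon$-regular and let $k,n\ge0$ be integers. The following hold with constants independent of $\lambda$.*

*(i) $R_k$ decreases in $k$, and $(n-k)a_n\le R_k\le5$ for $k\le n$.*

*(ii) If $|x-y|\le e^{-n}$, then $U^\lambda(y)-U^\lambda(x)\le R_n(y)$ and $R_k(y)-R_k(x)\le R_n(y)$.*

*(iii) $\sum_n e^n\int a_n^2\,dm\le C$.*

*(iv) $\int R_k\,d\sigma\le Ce^{-\varepsilon k/2}$.*

*(v) For every $x$,*
$$\int_{B(x,e^{-n})}\exp\Big(\frac{\varepsilon R_n(y)}{6a_n(x)}\Big)d\sigma(y)\le Ce^{-\varepsilon n}.$$

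*Proof.* (i) We have $R_k=\int_k^\infty a_s\,ds$, and $a_s$ decreases in $s$. Also $R_0\le U^\lambda+\|\lambda\|$.

(ii) In both cases the difference of the kernels is at most
$$\log^+\frac{|x-t|}{|y-t|}\le\log\Big(1+\frac{e^{-n}}{|y-t|}\Big).$$

(iii) Every $x$ is at distance at least $|t-t'|/2$ from $t$ or from $t'$. Therefore
$$p_n(x,t)p_n(x,t')\le\min\Big(1,\frac{2e^{-n}}{|t-t'|}\Big)^{1/2}\big(p_n(x,t)^{3/2}+p_n(x,t')^{3/2}\big).$$
Since $\int p_n(x,t)^{3/2}dm(x)\le Ce^{-n}$, the sum in (iii) is at most
$$C\iint\Big(1+\log\frac2{|t-t'|}\Big)d\lambda(t)\,d\lambda(t')\le C.$$

(iv) Use $\log(1+s)\le Cs^{\varepsilon/2}$ and (2).

(v) Put $r=e^{-n}$ and $p(t)=p_n(x,t)$. Apply Jensen's inequality to the probability measure $p\,d\lambda/a_n(x)$. It then suffices to show, for each $t$, that
$$\int_{B(x,r)}\Big(1+\frac r{|y-t|}\Big)^{\varepsilon/(6p(t))}d\sigma(y)\le Cr^\varepsilon .$$
If $|x-t|\ge2r$, then $\log(1+r/|y-t|)\le2r/|x-t|\le3p(t)$, so the integrand is bounded. If $|x-t|<2r$, then $p(t)>1/3$ and $|y-t|\le3r$. The integrand is then at most $(4r/|y-t|)^{\varepsilon/2}$, and (2) applies. ∎

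## 3. Proof of Theorem A

Let $\varphi$ be an extremal function of $\mathcal D_{Z(f)}$, normalized as in Lemma 1. It is outer, and we must show that $\varphi\in[f]$. Put
$$w=1-U^\nu,\qquad F=\min(|f|^2,1),\qquad d\sigma=\log(1/F)\,dm .$$
Then $0\le w\le1$, and $w=|\varphi|^2>0$ a.e. By (F1), $\mathcal E(w)<\infty$ and $\mathcal E(F)\le\mathcal E(|f|^2)<\infty$. Since $f$ is tame, $\sigma$ is $\varepsilon$-regular for some $\varepsilon\in(0,1]$. Fix
$$\beta=\varepsilon/4,\qquad A=3/\beta,\qquad K=36/\varepsilon .$$
Let $N\ge1$ be an integer. Constants $C$ below do not depend on $N$.

### Step 1. The cut-off

Choose $\tau\in(0,1/N)$ with $\sigma\{w<4\tau\}\le e^{-4N}/2$.

By (F6), there are nonempty open sets $O$ of arbitrarily small capacity such that, on $\mathbb T\setminus O$, both $f$ and $\varphi$ are continuous and every zero of $f$ is a zero of $\varphi$. Let $\mu$ be the measure attached to $O$ in (F6). Since $\sigma\ll m$ and $\int U^\mu dm=\|\mu\|\log2$, we can choose $O$ so that
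$$\|\mu\|<1/N,\qquad \sigma\{U^\mu>\tau\}\le e^{-4N}/2.$$

Put $\lambda=\nu+\mu$ and
$$\delta=w-\tau-U^\mu=1-\tau-U^\lambda .$$
Then $U^\lambda\le2$, and
$$\sigma\{\delta<w/2\}\le e^{-4N}. \tag{3}$$
On the compact set $\{x\notin O:|\varphi(x)|^2\ge\tau\}$, the function $F$ is bounded below by some $\eta\in(0,1]$. Off this set, $\delta\le0$ a.e. Hence
$$\delta\le0\quad\text{a.e. on }\{F<\eta\}. \tag{4}$$

With $R_k$ formed from $\lambda$, define
$$v=\inf_{k\ge N}\,\max\big(\delta-KR_k,\ e^{-k}\big),\qquad W=\max(F,v^6). \tag{5}$$
The purpose of (5) is this. At each scale $e^{-k}$, either $v(x)$ is already negligible, or $\delta(x)$ exceeds a large multiple of the local part of the potential. In the second case, Lemma 2(v) shows that $\delta$ can fall to zero near $x$ only on a set of very small $\sigma$-measure.

We have
$$\max(0,\delta-KR_N)\le v\le\delta^+\le w. \tag{6}$$
By Lemma 2(ii),
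$$v(x)-v(y)\le(K+1)R_n(y)\qquad\text{if }|x-y|\le e^{-n}. \tag{7}$$
By (4) and (6),
$$F\le W\le\min(1,F/\eta)\quad\text{a.e.} \tag{8}$$

### Step 2. The estimate $\mathcal E(W)\le C$

By symmetry we consider only pairs with $W(x)>W(y)$. If $W(x)=F(x)$, then $\Psi(W(x),W(y))\le\Psi(F(x),F(y))$. These pairs contribute at most $\mathcal E(F)$.

For the other pairs, $W(x)=v(x)^6$ and $v(y)<v(x)$. We then have two bounds:
$$\Psi(W(x),W(y))\le v(x)^6\log(1/F(y)), \tag{9}$$
$$\Psi(W(x),W(y))\le\Psi(v(x)^6,v(y)^6). \tag{10}$$

By (9), the pairs with $|x-y|>e^{-2}$ contribute at most $e^4\|\sigma\|$. Assign to each remaining pair the integer $n\ge2$ with $e^{-n-1}<|x-y|\le e^{-n}$. We put the pair in the first of the following cases that applies.

**Case 1: $v(x)\le e^{-\lfloor n/2\rfloor}$.** By (9), the contribution is at most $\sum_ne^{2n+2}e^{3-3n}\|\sigma\|\le C$.

**Case 2: $v(y)\ge e^{-An}$.** If $v(y)\ge v(x)/2$, the right side of (10) is at most $72(v(x)-v(y))^2$. Otherwise it is at most $6An\,v(x)^6\le48An\,(v(x)-v(y))^3$. By (7), in both cases it is at most $C(R_n(y)^2+nR_n(y)^3)$.

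Lemma 2(v), applied to $m$, gives
$$\int_{B(x,e^{-n})}R_n^q\,dm\le Ce^{-n}a_n(x)^q\qquad(q=2,3).$$
Since $na_n\le5$, Lemma 2(iii) bounds the contribution by $C\sum_ne^n\int a_n^2\,dm\le C$.

**Case 3: $y\in Y_n:=\bigcup_{k>An}\{KR_k>e^{-\beta k}\}$.** By Lemma 2(iv) and Chebyshev's inequality,
$$\sigma(Y_n)\le C\sum_{k>An}e^{-\beta k}\le Ce^{-3n}.$$
By (9), the contribution is at most $C\sum_ne^{2n}e^{-3n}\le C$.

Every pair not covered so far satisfies
$$v(x)>e^{-\lfloor n/2\rfloor}\ge e^{-n/2},\qquad \delta(y)\le2v(y)^\beta\le2e^{-3n}. \tag{11}$$
To see the second statement, take any $s$ with $v(y)<s<e^{-An}$. By (5) there is $k$ with $e^{-k}<s$ and $\delta(y)-KR_k(y)<s$. Then $k>An$. As $y\notin Y_n$, we get $\delta(y)<s+e^{-\beta k}\le2s^\beta$. Now let $s\downarrow v(y)$.

**Case 4: $n\ge2N$.** The index $k=\lfloor n/2\rfloor$ is allowed in (5), and $v(x)>e^{-k}$. So (11) gives
$$\delta(x)-KR_k(x)\ge v(x)\ge\delta(y).$$
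By Lemma 2(i) and (ii),
$$R_n(y)\ge\delta(x)-\delta(y)\ge KR_k(x)\ge\tfrac12Kn\,a_n(x).$$
For fixed $x$, Lemma 2(v) shows that such points $y\in B(x,e^{-n})$ have $\sigma$-measure at most $Ce^{-\varepsilon Kn/12}=Ce^{-3n}$. By (9), the contribution is again at most $C\sum_n e^{-n}$.

**Case 5: $n<2N$ and $\delta(y)<w(y)/2$.** Here $|x-y|>e^{-2N}$. By (9) and (3), the contribution is at most $1$.

**Case 6: $\delta(y)\ge w(y)/2$.** By (11) and (6),
$$w(y)\le4v(y)^\beta\le4e^{-3n}\le e^{-2n}\le\min\big(e^{-4},\,w(x)^4\big).$$
Hence $w(x)-w(y)\ge w(x)/2$, and
$$\beta\log\frac1{v(y)}\le\log\frac4{w(y)}\le2\log\frac1{w(y)}\le\frac83\log\frac{w(x)}{w(y)} .$$
So the right side of (10) is at most $6w(x)\log(1/v(y))\le C\,\Psi(w(x),w(y))$. The contribution is at most $C\mathcal E(w)$.

This proves $\mathcal E(W)\le C$.

### Step 3. The limit

Let $g_N$ be the outer function with $|g_N|^2=W$ and $g_N(0)>0$. By Step 2 and (F1), the sequence $(g_N)$ is bounded in $\mathcal D$. By (8) and (F2), $g_N\in[f]$.

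By (6), $0\le w-v\le\tau+U^\mu+KR_N$. By Lemma 2(iv) and the choice of $\tau$ and $\mu$, this tends to $0$ in $L^1(m)$ as $N\to\infty$. Since $|\log W|\le\log(1/F)$, dominated convergence gives
$$\log W\to\log\max(F,w^6)\quad\text{in }L^1(m).$$
So $g_N$ converges pointwise in $\mathbb D$, and hence weakly in $\mathcal D$, to an outer function $g$ with $|g|^2=\max(F,w^6)$. Therefore $g\in[f]$.

As $\varphi$ is bounded, its powers belong to $\mathcal D$. Since $|\varphi^6|\le|g|$ a.e., (F2) gives $\varphi^6\in[f]$. By (F3) and (F4), $[\varphi^6]=[\varphi]=\mathcal D_{Z(f)}$. ∎

### Proof of the Corollary

We first show that *if $h\in\mathcal D$ is outer and $[h]$ contains a tame function $g$, then $[h]=\mathcal D_{Z(h)}$.*

Let $\psi$ be an extremal function of $[h]$. It is outer, and
$$\log^+(1/|\psi|)\le\log^+(1/|g|)+\log^+|g/\psi|.$$
The last term is in $L^2$ by (F4), so $\psi$ is tame. Theorem A gives $[h]=[\psi]=\mathcal D_{Z(\psi)}$. Since $h\in\mathcal D_{Z(\psi)}$ and $\psi\in\mathcal D_{Z(h)}$, the sets $Z(h)$ and $Z(\psi)$ differ by a polar set. This proves the claim.

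Part (a) now follows from the representation $\mathcal M=\Theta H^2\cap[h]$ in (F4).

For (b), let $g$ be the outer function with $|g|=\operatorname{dist}(\cdot,E)$. It is tame. For $0<b\le a\le2$ we have $\Psi(a^2,b^2)\le C(a-b)^2\log(4/b)$. Since the distance function is Lipschitz, (F1) gives $g\in\mathcal D$. By (F5), $g\in[f]$, and the claim applies. ∎

## 4. Proof of Theorem B

Necessity follows from $[f]\subset\mathcal D_{Z(f)}$. Conversely, suppose that $Z(f)$ is polar and that $T(f)\subset\bigcup_jE_j$, with each $E_j$ closed and of upper box dimension less than $1$.

Let $\psi$ be an extremal function of $[f]$ with $|\psi|\le1$. It is outer, and $Z(\psi)$ is polar because $f\in\mathcal D_{Z(\psi)}$. Put $\chi=z\psi$ and $u=\log(1/|\psi|)\ge0$. In $\mathbb D$, the function $u$ is the Poisson integral of its boundary values.

Call $x\in\mathbb T$ *regular* if some $g\in[f]$ continues analytically to a neighbourhood of $x$ with $g(x)\neq0$. Let $\Sigma$ be the closed set of points that are not regular.

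**Step 1. At regular points, $\chi$ is analytic and nonzero.** We use the resolvent argument of [HS, RS3]. Take $x$ and $g$ as above and put $G=zg$, so that $\psi\perp[G]$. For $\zeta$ near $x$,
$$q_\zeta(z)=\frac{1-G(z)/G(\zeta)}{z-\zeta}$$
is an analytic $\mathcal D$-valued function of $\zeta$. If $|\zeta|>1$, then $G/(z-\zeta)\in[G]$, and so
$$\langle q_\zeta,\psi\rangle=\langle(z-\zeta)^{-1},\psi\rangle=-\zeta^{-1}\,\overline{\chi'(1/\bar\zeta)} .$$
Thus $\chi$ continues analytically across $x$. By Lemma 1(ii), $\partial_r|\chi|^2>0$ on $\mathbb T\setminus\Sigma$. In particular $\chi\neq0$ there.

If $\Sigma=\emptyset$, then $|\psi|$ is bounded below on $\mathbb T$, and $1\in[f]$ by (F2). So assume $\Sigma\ne\emptyset$. We derive a contradiction.

**Step 2. A bound off $\Sigma$.** Let $x\in\mathbb T$ satisfy $0<s=\operatorname{dist}(x,\Sigma)\le1/2$, and let $\xi\in\Sigma$ be a nearest point. We claim that
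$$u(x)\le C+C\,u((1-s)\xi). \tag{12}$$

Extend $V=-\log|\chi|$ outside the disc by $V(z)=V(1/\bar z)$. Near a regular point, $|\chi|$ increases along radii. So near such a point $V$ is the maximum of the harmonic functions $-\log|\chi(z)|$ and $-\log|\chi(1/\bar z)|$. Hence $V$ is subharmonic in $\{|z-x|<s\}$.

Put $\Delta=\mathbb D\cap\{|z-x|<s/2\}$. The sub-mean value inequality and reflection give
$$u(x)\le C+Cs^{-2}\int_\Delta u\,dA .$$
The Poisson kernel satisfies
$$s^{-2}\int_\Delta P(z,y)\,dA(z)\le CP((1-s)\xi,y).$$
Indeed, for $|y-x|\le4s$ use $P(z,y)\le2/|z-y|$, and otherwise compare the kernels pointwise. This proves (12).

**Step 3. Localization.** For $j\ge2$ consider the closed sets
$$H_j=\{\xi\in\mathbb T:\ u(r\xi)\le j(1-r)^{-1+1/j}\text{ for all }0\le r<1\}.$$
Since $f/\psi\in H^2$, we have $|f(z)|\le C(1-|z|)^{-1/2}|\psi(z)|$. So the sets $H_j$ and $E_j$ together cover $\mathbb T$. By Baire's theorem there are $\xi_0\in\Sigma$ and $r_0\in(0,1/2)$ such that $\Sigma\cap B(\xi_0,3r_0)$ lies in one of these sets.

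Let $I=B(\xi_0,r_0)$, and let $p$ be the monic quadratic vanishing at the endpoints of $I$. Define outer functions $h$ and $g$ by
$$|h|=\begin{cases}|p\psi|&\text{on }I,\\ |p|&\text{off }I,\end{cases}\qquad |g|=\begin{cases}|p|&\text{on }I,\\ |p\psi|&\text{off }I.\end{cases}$$

Both are bounded, and both lie in $\mathcal D$, as in the fusion lemma of [EKR]. To check this, use (F1). Pairs lying both in $I$ or both outside $I$ are controlled by $D(p)$ or $D(p\psi)$. For the other pairs $|p(x)|,|p(y)|\le2|x-y|$, so integrability of the logarithms suffices.

Also $|h|\ge|p\psi|$ in $\mathbb D$, so $Z(h)$ is polar. We show that $h$ is cyclic.

*Suppose $\Sigma\cap B(\xi_0,3r_0)\subset E_j$.* By Step 1, $u\mathbf 1_I$ is locally bounded on $\mathbb T\setminus E_j$. So $\underline Z(h)\subset E_j\cup\partial I$, and $h$ is cyclic by Corollary (b).

*Suppose $\Sigma\cap B(\xi_0,3r_0)\subset H_j$.* Every point of $I$ has its nearest points of $\Sigma$ in $H_j$. Let $x\in I$ and $r\le r_0$. If $\operatorname{dist}(x,\Sigma)\le2r$ and $\xi\in\Sigma$ is a nearest point, then
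$$\int_{B(x,r)}u\,dm\le Cr\,u((1-r)\xi)\le Cr^{1/j}.$$
Otherwise (12) gives $u\le Cr^{-1+1/j}$ on $I\cap B(x,r)$. So $u\mathbf 1_I\,dm$ is $(1/j)$-regular. As $\log|p|\in L^2$, the function $h$ is tame, and it is cyclic by Theorem A.

Now $gh$ is a constant multiple of $p^2\psi\in[f]$. By (F3), $[g]=[g]\cap[h]=[gh]\subset[f]$. But $g/p$ is outer with modulus $1$ on $I$, so $g$ is analytic and nonzero at $\xi_0$. This contradicts $\xi_0\in\Sigma$. ∎

## 5. Proof of Theorem C

As in [CFG] and [M], smallness is passed from each generation of a Cantor construction to the previous one. What is needed in addition is a building block whose logarithm is small in some $L^p$ with $p>1$.

**Lemma 3.** *Fix $\Gamma\ge2$ and define $p\in(1,2)$ by $1-1/p=1/(2\Gamma)$. Let $\rho>0$ be small and $\ell=\rho^\Gamma$. There is a function $b$, analytic and zero-free near $\overline{\mathbb D}$, such that:*

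*(i) $|b|\le1$ on $\overline{\mathbb D}$, and $|b|\le e^{-\rho/(3\ell)}$ on the arc of length $\ell$ centred at $1$;*

*(ii) $|1-b(z)|\le3\sqrt\rho/|1-z|$ and $|b'(z)|\le3\sqrt\rho/|1-z|^2$ on $\overline{\mathbb D}$;*

*(iii) $D(b)\le C/\log(1/\rho)$, with $C$ absolute;*

*(iv) $\|\log|b|\|_{L^p(\mathbb T)}\le C_\Gamma\,\rho^{1/4}\log(1/\rho)$.*

*Proof.* Put $Q=\rho^{-1/2}\ge e$. For $\operatorname{Re}s>0$ let
$$\alpha(s)=\frac1{\log Q}\int_1^Q\frac s{t+s}\,\frac{dt}t,\qquad \omega(s)=\frac s{1+s}\,e^{-1/s}.$$
Define $b(z)=\alpha(s)\omega(s)$ with $s=(1+\ell-z)/\rho$.

We have $|\alpha|,|\omega|\le1$ and $\operatorname{Re}\alpha>0$. On the arc in (i), $\operatorname{Re}(1/s)\ge\rho\ell/(3\ell/2)^2\ge\rho/(3\ell)$. This proves (i).

Direct computation gives
$$|1-\alpha|\le\frac Q{|s|},\qquad|\alpha|\le\frac{2|s|^{1/2}}{\log Q},\qquad \alpha'=\frac{Q-1}{(1+s)(Q+s)\log Q},$$
$$|1-\omega|\le\frac2{|s|},\qquad|\omega'|\le\frac2{|s||1+s|}.$$
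These imply (ii). Over the right half-plane they also give $\int|\alpha'|^2dA\le C/\log Q$ and $\int|\alpha\omega'|^2dA\le C/\log^2Q$. This proves (iii).

For $z\in\overline{\mathbb D}$ and $1\le t\le Q$ we have $|s|/(t+|s|)\ge\ell/2$. Hence $\operatorname{Re}\frac s{t+s}\ge(\ell/2)^2$, and
$$\log\frac1{|b(z)|}\le3\log\frac2\ell+\frac\rho{|1+\ell-z|}.$$
We use this where $|1-z|\le6\sqrt\rho$. On that arc the first term has $L^2$ norm at most $C\rho^{1/4}\log(2/\ell)$. The second has $L^p$ norm at most $C_p\,\rho\,\ell^{1/p-1}=C_p\sqrt\rho$. On the rest of $\mathbb T$, (ii) gives $\log(1/|b|)\le6\sqrt\rho/|1-z|$, whose $L^2$ norm there is at most $C\rho^{1/4}$. This proves (iv). ∎

### The construction

Generation $k$ consists of:

- a family $\mathcal I_k$ of $N_k$ disjoint closed arcs of length $\ell_k$, with union $S_k$;
- a number $L_k\ge N_k$;
- a function $f_k$, analytic and zero-free near $\overline{\mathbb D}$, with $|f_k|\le1$ on $\overline{\mathbb D}$ and $|f_k|\le e^{-L_k}$ on $S_k$.

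Start with one arc of length $1$, a large absolute constant $L_0$, and $f_0\equiv e^{-L_0}$.

Given generation $k$ and a large integer $M$, put
$$\Gamma=(k+2)N_ke^{L_k},\qquad\rho=\exp(-Me^{-L_k}),\qquad\ell_{k+1}=\rho^\Gamma,\qquad L_{k+1}=\frac\rho{3\ell_{k+1}} .$$
Divide each arc of $\mathcal I_k$ into $M$ cells of length $\theta=\ell_k/M$. Let $X$ be the set of their $N_{k+1}=MN_k$ midpoints. Let $\mathcal I_{k+1}$ consist of the arcs of length $\ell_{k+1}$ centred at the points of $X$. With $b$ from Lemma 3, put
$$\Pi(z)=\prod_{\xi\in X}b(\bar\xi z),\qquad f_{k+1}=f_k\Pi .$$
By Lemma 3(i), $|f_{k+1}|\le e^{-L_{k+1}}$ on $S_{k+1}$. Also
$$\frac{N_{k+1}}{\log(1/\ell_{k+1})}=\frac1{k+2}. \tag{13}$$

Let $M\to\infty$ with $k$ fixed. Then $\Gamma$ and $p$ stay fixed, $N_{k+1}$ and $1/\theta$ grow linearly in $M$, and $\rho$ decays exponentially. By Lemma 3, $\log|\Pi|\to0$ in $L^p(\mathbb T)$. Moreover, $\Pi\to1$ and $\Pi'\to0$ uniformly on $\overline{\mathbb D}$ outside any neighbourhood of $S_k$.

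If $\xi\in X$ is nearest to $z$, then $|\Pi'(z)|\le|b'(\bar\xi z)|+CN_{k+1}\sqrt\rho/\theta^2$. Therefore
$$D(\Pi)\le2N_{k+1}D(b)+o(1)\le CN_ke^{L_k}+o(1).$$

Fix a neighbourhood $\Omega_k$ of $S_k$ in $\overline{\mathbb D}$, within distance $2^{-k}$ of $S_k$, on which $|f_k|\le2e^{-L_k}$. Note that $(f_{k+1}-f_k)'=f_k'(\Pi-1)+f_k\Pi'$. For all large $M$ we therefore have $S_{k+1}\subset S_k$ and:

(a) $\|f_{k+1}-f_k\|_\infty^2+D(f_{k+1}-f_k)\le CN_ke^{-L_k}$;

(b) $|\Pi-1|\le2^{-k}$ on $\overline{\mathbb D}\setminus\Omega_k$, and $\|\log|\Pi|\|_{L^1}\le2^{-k}$;

(c) $\int\Phi(\log(1/|f_{k+1}|))\,dm\le\int\Phi(\log(1/|f_k|))\,dm+2^{-k}$;

(d) $L_{k+1}\ge\max(N_{k+1},L_k+1)$.

For (c) we used the convergence in $L^p$, the continuity of $\Phi$, and the bound $\Phi(t)\le C_p(1+t^p)$.

### Passing smallness to the previous generation

Say that $g\in\mathcal D$ has property $P_k$ if the mean of $|g|^2$ over each arc of $\mathcal I_k$ is at most $e^{-L_k/2}$. We claim that, for all large $M$:

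(e) if $\|g\|\le1$ and $g$ has $P_{k+1}$, then $g$ has $P_k$.

Let $\xi\in X$ and $z_\xi=(1-\rho^2)\xi$. By Chebyshev's inequality, $|g|^2\le2e^{-L_{k+1}/2}$ on at least half of the arc of $\mathcal I_{k+1}$ centred at $\xi$. On that arc $P(z_\xi,\cdot)\ge c\rho^{-2}$, because $\ell_{k+1}\le\rho^2$. By Jensen's inequality, the Poisson integral of $\log^+|g|$ at $z_\xi$ is at most $\frac12\log(1+2\rho^{-2})$. Since $\ell_{k+1}L_{k+1}=\rho/3$, we get
$$\log|g(z_\xi)|\le\tfrac12\log(1+2\rho^{-2})-c/\rho\le\log\rho$$
for large $M$.

Let $y$ lie in the cell of $\xi$. Join $z_\xi$ to $(1-\theta)y$, first along the radius and then along the circle $|z|=1-\theta$. On this path choose a chain of at most $C\log(1/\rho)$ points $z_i$ with $|z_{i+1}-z_i|\le(1-|z_i|)/4$, such that the discs $\{|z-z_i|<(1-|z_i|)/2\}$ have bounded overlap. Each $|g(z_{i+1})-g(z_i)|^2$ is at most $C$ times the integral of $|g'|^2$ over the corresponding disc. By Cauchy–Schwarz,
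$$|g((1-\theta)y)|^2\le2\rho^2+C\log\frac1\rho\int_{\mathbb D\cap\{|z-\xi|<3\theta\}}|g'|^2dA .$$

The regions on the right have bounded overlap as $\xi$ varies. So the mean of $|g((1-\theta)y)|^2$ over an arc $I\in\mathcal I_k$ is at most
$$2\rho^2+\frac{C\log(1/\rho)}M=2\rho^2+Ce^{-L_k}.$$
By Parseval's identity, $\int|g(y)-g((1-\theta)y)|^2dm\le\theta D(g)\le\ell_k/M$. Hence the mean of $|g|^2$ over $I$ is at most $C(e^{-L_k}+\rho^2+1/M)$, with $C$ absolute. As $L_k\ge L_0$ is large, (e) holds for large $M$.

Fix $M$ satisfying (a)–(e). This completes the inductive step.

### The limit

By (a) and (d), $f_k$ converges uniformly and in $\mathcal D$ to a function $f$ with $|f|\le1$. By (b), $\log|f_k|$ converges in $L^1$, so $f$ is outer. By (c) and Fatou's lemma, $\Phi(\log(1/|f|))\in L^1$.

By (b), $f$ has no zeros outside $S=\bigcap_kS_k$. A short arc of length $\ell$ has capacity at most $C/\log(1/\ell)$. So (13) and subadditivity show that $S$ is polar.

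Let $g$ be a polynomial multiple of $f$ with $\|g\|\le1$. Since $|f|\le e^{-L_k}$ on $S_k$, the function $g$ has $P_k$ for all large $k$. By (e), it has $P_0$. If $f$ were cyclic, the constant $1$ would be a limit of such functions and would have $P_0$, which is false. ∎

## References

[AR] A. Aleman, S. Richter, *Cyclicity and iterated logarithms in the Dirichlet space*, arXiv:2409.20298.

[BS] L. Brown, A. L. Shields, *Cyclic vectors in the Dirichlet space*, Trans. Amer. Math. Soc. 285 (1984), 269–303.

[C] L. Carleson, *A representation formula for the Dirichlet integral*, Math. Z. 73 (1960), 190–196.

[CFG] B. Chen, X. Fang, F. Guo, *The Brown–Shields conjecture: two approximation theorems and a counterexample*, arXiv:2611.16997.

[EKMR] O. El-Fallah, K. Kellay, J. Mashreghi, T. Ransford, *A Primer on the Dirichlet Space*, Cambridge University Press, 2014.

[EKR] O. El-Fallah, K. Kellay, T. Ransford, *On the Brown–Shields conjecture for cyclicity in the Dirichlet space*, Adv. Math. 222 (2009); arXiv:0809.4557.

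[HS] H. Hedenmalm, A. Shields, *Invariant subspaces in Banach spaces of analytic functions*, Michigan Math. J. 37 (1990).

[KO] G. Kozma, A. Olevskiĭ, *Singular distributions, dimension of support, and symmetry of Fourier transform*, Ann. Inst. Fourier 63 (2013).

[M] B. Malman, *Polar Carleson zero set preventing Dirichlet cyclicity*, arXiv:2611.32235.

[R] S. Richter, *Invariant subspaces of the Dirichlet shift*, J. Reine Angew. Math. 386 (1988).

[RSh] S. Richter, A. Shields, *Bounded analytic functions in the Dirichlet space*, Math. Z. 198 (1988).

[RS1] S. Richter, C. Sundberg, *A formula for the local Dirichlet integral*, Michigan Math. J. 38 (1991).

[RS2] S. Richter, C. Sundberg, *Multipliers and invariant subspaces in the Dirichlet space*, J. Operator Theory 28 (1992), 167–186.

[RS3] S. Richter, C. Sundberg, *Invariant subspaces of the Dirichlet shift and pseudocontinuations*, Trans. Amer. Math. Soc. 341 (1994).

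[RY] S. Richter, F. Yilmaz, *Regularity for generators of invariant subspaces of the Dirichlet shift*, J. Funct. Anal. 277 (2019).
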